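# Temperature chaos for the continuum directed random polymer down to the predicted scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the free energies of the continuum directed random polymer at inverse temperatures $\beta_1<\beta_2$, in the same white noise. We prove that they converge to independent directed landscapes whenever $\beta_1\to\infty$ and $\beta_2-\beta_1\gg\beta_1^{1/3}$. This is the whole range conjectured by Ganguly, Ginsburg and Himwich, who proved the result for $\beta_2/\beta_1\to\infty$. We also determine the sharp scale at which the free energy decorrelates under a perturbation of the noise.

## 1. Introduction

Let $\xi$ be space-time white noise, and let $Z^\xi_\beta(t,x;t',y)$ be the fundamental solution of $\partial_tZ=\frac12\partial_y^2Z+\beta Z\xi$. The scaled free energy is
$$\mathfrak H^\xi_\beta(t,x;t',y)=\frac{2^{1/3}}{\beta^{4/3}}\Big(\log Z^\xi_\beta\big(t,2^{1/3}\beta^{2/3}x;t',2^{1/3}\beta^{2/3}y\big)-2\log\beta+\frac{(t'-t)\beta^4}{24}\Big).$$
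Wu [Wu] proved that, as $\beta\to\infty$, it converges in law to the directed landscape of [DOV]. All such convergences are locally uniform on $\{t<t'\}$.

**Previous results.** Ganguly, Ginsburg and Himwich [GGH, Theorem 1.7] proved that $\mathfrak H^\xi_{\beta_1}$ and $\mathfrak H^\xi_{\beta_2}$ are asymptotically independent if $\beta_1\to\infty$ and $\beta_2/\beta_1\to\infty$. Following Fisher and Huse [FH], they conjectured that $\beta_2-\beta_1\gg\beta_1^{1/3}$ suffices [GGH, Conjecture 1.6]. To my knowledge, no case with $\beta_2/\beta_1$ bounded was known.

For perturbations of the noise, Ganguly and Hammond [GH] located the transition for geodesic overlap in Brownian last passage percolation, and Bhatia [Bh] removed a subpolynomial loss. Noise sensitivity results appear in [HiP] and [AHT]. Decorrelation of the energy throughout the supercritical regime is listed as open in [GGH] and [Bh].

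**New results.** Let $\mathcal L_1,\mathcal L_2$ be independent directed landscapes.

**Theorem 1.** *If $\beta_1\to\infty$ and $(\beta_2-\beta_1)/\beta_1^{1/3}\to\infty$, then $(\mathfrak H^\xi_{\beta_1},\mathfrak H^\xi_{\beta_2})\to(\mathcal L_1,\mathcal L_2)$ in law.*

Write $\xi^s=e^{-s}\xi+\sqrt{1-e^{-2s}}\,\tilde\xi$, where $\tilde\xi$ is an independent copy of $\xi$.

**Theorem 2.** *As $\beta\to\infty$, the pair $(\mathfrak H^\xi_\beta,\mathfrak H^{\xi^s}_\beta)$ converges in law to $(\mathcal L_1,\mathcal L_2)$ if $s\beta^{4/3}\to\infty$, and to $(\mathcal L_1,\mathcal L_1)$ if $s\beta^{4/3}\to0$.*

The conjecture in [GGH] also predicts stability for $\beta_2-\beta_1\ll\beta_1^{1/3}$, and it has a lattice version. Neither is proved here.

**Method.** By Brownian scaling, time $1$ at inverse temperatures $(\beta_1,\beta_2)$ is equivalent to time $n=\beta_1^4$ at $(1,\gamma)$, where $\gamma=\beta_2/\beta_1$. The hypothesis of Theorem 1 becomes $(\gamma-1)n^{1/6}\to\infty$.

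We work with the stationary polymer on a cylinder of circumference of order $n^{2/3}$. As in [Ch], the covariance of two free energies is an integral over $s$ of the overlap of polymers in $\xi$ and $\xi^s$. Section 3 shows that the temperature gap makes this overlap $o(n)$. Section 4 shows that only $s=O(n^{-1/3})$ contributes. The covariance is therefore $o(n^{2/3})$, and Section 5 deduces the theorems.

## 2. Preliminaries

In Sections 2–4, inverse temperatures $\gamma$ lie in a fixed interval $[1,\Gamma]$. The noise is either white on the line, or the periodic extension of a white noise on $\mathbb R\times\mathbb T$, where $\mathbb T=\mathbb R/L\mathbb Z$. A *bridge* is a function on $\mathbb T$ whose increments are those of a Brownian bridge with variance parameter $\gamma^2$.

### 2.1. Known facts

Let $D$ be the Malliavin derivative and $D^*$ its adjoint. We use the identities [Nu, Ch]
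$$\operatorname{Cov}(F(\xi),G(\xi^s))=\int_s^\infty e^{-u}\,\mathbb E\langle DF(\xi),DG(\xi^u)\rangle\,du,\tag{2.1}$$
$$\mathbb E(D^*f)^2=\mathbb E\|f\|^2+\mathbb E\iint D_zf(z')\,D_{z'}f(z)\,dz\,dz'.\tag{2.2}$$

The kernel $Z$ is continuous and positive, and satisfies the Chapman–Kolmogorov equation [AJRS, CGS]. It has all positive and negative moments, which justifies the differentiations below for fixed $n$ and $L$. It is also *totally positive*: at fixed times,
$$Z(x,y)Z(x',y')\ge Z(x,y')Z(x',y)\qquad(x\le x',\ y\le y').$$

For a duration $r$ and an initial law $\nu$, let $\mathbf W_\nu$ be $e^{\gamma^4r/24}$ times the unnormalized polymer measure on paths $X:[0,r]\to\mathbb R$ with free endpoint. Up to constants, the chaos kernels of $\mathbf W_\nu[\Phi]$ are the multipoint densities of Wiener measure weighted by $\Phi$. This has two standard consequences.

* *Locality.* The weight of a set of paths confined to a region depends only on the noise in that region.
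* *Shear.* For piecewise linear $\psi$ with $\psi(0)=0$, jointly in $\Phi$,
$$\mathbf W_\nu\big[e^{\int\dot\psi\,dX-\frac12\int\dot\psi^2}\Phi(X)\big]\overset d=\mathbf W_\nu[\Phi(X+\psi)].$$

We also use three deeper results.

**(A) Tails** [CG1, CG2]. On the line, for $r\ge1$ and $m\ge0$,
$$\mathbb P\big(|\log Z_\gamma(0,0;r,0)+\gamma^4r/24|>mr^{1/3}\big)\le Ce^{-cm^{3/2}}.$$

**(B) Invariant measures** [CGS, after rescaling]. Let $g,B$ be independent bridges, let $\mu>0$, and put
$$g^+(x)=g(x)+\log\int_{-\infty}^xe^{B(y)+\mu y-g(y)}\,dy.$$
Then $g^+(x)-\mu x$ is a bridge. The law of $(g,g^+)$, each modulo constants, is invariant when both evolve by $g\mapsto\log\int Ze^g$ in the same periodic noise.

**(C) Smooth approximation** [HaP]. On $\mathbb T$, with continuous initial data, the solutions for space-time mollified noise converge uniformly in probability to the Itô solution, after a constant is subtracted from the potential.

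### 2.2. Three estimates

For a function $\phi$ on $\mathbb T$, put $\Psi(\phi)=\log\int_{\mathbb T}e^\phi$ and $\rho^\phi=e^{\phi-\Psi(\phi)}$.

**Lemma 2.1.** *Let $h,g$ be independent bridges and $\rho=\rho^{h+g}$. Fix $R\ge1$, and let $V(x)$ be the exponential of the sum of the oscillations of $h$ and $g$ on $[x-R,x+R]$. For each $p\ge1$, both $\mathbb E\int\rho V^p$ and $\mathbb E(\int\sqrt\rho)^p$ are bounded uniformly in large $L$.*

*Proof.* The function $\phi=h+g$ is independent of $h-g$. Rotate so that $\phi$ is maximal at $0$. By Vervaat's theorem, $\mathbf e=\max\phi-\phi$ is a Brownian excursion. On $[0,2L/3]$, and on its mirror image, its law has bounded density with respect to a Bessel(3) process.

Consequently $\|e^{-\mathbf e(x)}\|_{5/4}\le C(1+|x|)^{-6/5}$ for $|x|\le L/2$. Moreover $V(x)$, $\int e^{-\mathbf e/2}$ and $1/\int e^{-\mathbf e}$ have uniformly bounded moments of every order. Since $\rho=e^{-\mathbf e}/\int e^{-\mathbf e}$, Hölder's inequality gives both claims. ∎

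Note that $\rho\le V$, because $\rho$ integrates to $1$.

**Lemma 2.2.** *There is a constant $A_0$ with the following property. Let $r=\sigma^3\ge1$, and in the periodic case let $L\ge A_0\sigma^2$. Let $J$ be an interval of length $\sigma^2$, and let $\nu$ be a point mass in $J$ or the uniform law on $J$. Put $\mathrm{Far}(k)=\{\sup_t|X_t-X_0|\ge k\sigma^2\}$. Then for $k\ge0$ and $p\ge1$,*
$$\mathbb E\,\mathbf W_\nu(\mathrm{Far}(k))^{1/\sigma}\le Ce^{-ck^2},\qquad \|\log\mathbf W_\nu(X_r\in J)\|_p\le C_p\sigma.$$

*Proof.* Put $m_*=\mathbb E\,\mathbf W_\nu[1]^{1/\sigma}<\infty$. We first bound $m_*$ on the line.

By (A) and shear, $\|\log Z(0,x;r,y)+\gamma^4r/24\|_1\le C\sigma$ for $x,y\in J$. For $x_0\in J$,
$$Z(-r,x_0;2r,x_0)\ge\int_J\int_JZ(-r,x_0;0,x)\,Z(0,x;r,y)\,Z(r,y;2r,x_0)\,dx\,dy.$$
Condition on the middle kernel and apply Jensen's inequality to the outer factors. With (A), this gives $\mathbb E\,\mathbf W_\nu(X_r\in J)^{1/\sigma}\le C$ for uniform $\nu$. For a point mass, omit the first time interval.

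By shear, $\mathbf W_\nu(X_r\in J+k\sigma^2)$ is stochastically at most $e^{-(k^2/2-|k|)\sigma}\mathbf W_\nu(X_r\in J)$. Summing over $k\in\mathbb Z$ gives $m_*\le C$ on the line.

Now take either noise. A path in $\mathrm{Far}(k)$ has, for some $j\ge0$, an increment of size at least $ck\sigma^22^{-j/4}$ over a dyadic interval of length $2^{-j}r$. By shear and the exponential Markov inequality, the weight of each such event, with a given sign, is stochastically at most $e^{-c'k^22^{j/2}\sigma}\mathbf W_\nu[1]$. Summing gives
$$\mathbb E\,\mathbf W_\nu(\mathrm{Far}(k))^{1/\sigma}\le Ce^{-ck^2}m_*.$$
Paths outside $\mathrm{Far}(A_0/4)$ do not feel the periodicity. So in the periodic case $m_*\le C+Ce^{-cA_0^2}m_*$, and the first claim follows for large $A_0$.

Let $Y=\log\mathbf W_\nu(X_r\in J)$. The first claim controls its upper tail. On the line, Jensen's inequality gives $Y\ge-C\sigma$ with probability at least $0.9$. Discarding $\mathrm{Far}(A_0/4)$, with $A_0$ large, we find for both noises that
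$$\mathbb P(Y\le-C'\sigma)\le\tfrac14,\qquad\mathbb P(Y\le C'\sigma)\ge\tfrac34.$$
By spatial mollification, $Y$ is a limit of convex functions of the noise, so its distribution function is log-concave (compare [PV]). Hence $\mathbb P(Y\le-(2j+1)C'\sigma)\le3^{-j}$ for $j\ge0$. ∎

For periodic noise and functions $a,g$ on $\mathbb T$, define
$$F_r^{a,g}=\log\int_0^L\!\!\int_{\mathbb R}e^{a(x)}Z(0,x;r,y)e^{g(y)}\,dy\,dx.$$
This is $1$-Lipschitz in each of $a,g$ for the supremum norm. Covering $\mathbb T$ by intervals $J$, Lemma 2.2 gives
$$\|F_r^{0,0}+\gamma^4r/24\|_4\le C\sqrt L\qquad(r\ge1,\ L\ge A_0r^{2/3}).\tag{2.3}$$

**Lemma 2.3.** *Let $\gamma=1$ and $r\ge1$. Let $Z$ be either $Z(0,0;r,0)$ on the line, or $\int e^{a(x)}Z(0,x;r,y)\,dx$ for an independent bridge $a$ and periodic noise with $L\ge A_0r^{2/3}$. Then*
$$\|\log Z(\xi)-\log Z(\xi^s)\|_p\le C_p\sqrt{sr}.$$

*Proof.* Normalize $a(y)=0$ and put $v=D\log Z\ge0$. The kernel $D^kZ/Z$ is the $k$-point density of the polymer. So Jensen's inequality gives $\langle D^kZ,v^{\otimes k}\rangle\ge Z\|v\|^{2k}$, and hence $\|D^kZ\|\ge Z\|v\|^k$. Therefore
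$$\mathbb E\big[Z^2e^{\|v\|^2}\big]\le\sum_k\frac{\mathbb E\|D^kZ\|^2}{k!}\le e^{Cr}.$$
The last bound is the usual second moment estimate: by the chaos expansion, the sum is the second moment of $Z$ at inverse temperature $\sqrt2$.

Lemma 2.2 gives $\|(\log Z)^-\|_p\le C_pr$. Thus $\|v\|^2$ has $L^p$ norm at most $C_pr$. Finally, differentiate $\log Z$ along $\xi\cos\theta+\tilde\xi\sin\theta$ for $0\le\theta\le\arccos e^{-s}\le C\sqrt s$. Given the current noise, the derivative is a centered Gaussian with variance $\|v\|^2$. ∎

### 2.3. The stationary polymer

From now on $L=An^{2/3}$, where $A\ge A_0$ is fixed and $n$ is large. Constants may depend on $A$ and $\Gamma$.

Take independent bridges $h_0,g_n$ vanishing at $0$, and put
$$h_t(y)=\log\int e^{h_0(x)}Z(0,x;t,y)\,dx,\qquad g_t(x)=\log\int Z(t,x;n,y)e^{g_n(y)}\,dy.$$
By (B), $h_t$ and $g_t$ are independent bridges for each $t$. Put $\phi_t=h_t+g_t$ and $\rho_t=\rho^{\phi_t}$. Then $\rho_t$ is the quenched density of the polymer at time $t$. The free energy $F=F_n^{h_0,g_n}$ satisfies
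$$F=\Psi(\phi_t),\qquad D_{t,x}F=\gamma\rho_t(x),\qquad\operatorname{Var}F\le Cn^{2/3}.\tag{2.4}$$
Write $\bar F=\mathbb E[F\mid\xi]$.

## 3. The overlap at two temperatures

Consider two stationary polymers with independent boundary data, inverse temperatures $\gamma_1\neq\gamma_2$, and noises $\xi$ and $\xi^u$. We suppress $t$ and write $\phi_i,\rho_i,V_i$ for the objects attached to polymer $i$.

**Proposition 3.1.** *Uniformly in $u\in[0,1]$,*
$$\frac1n\int_0^n\mathbb E\int_{\mathbb T}\rho_1\rho_2\,dx\,dt\le C\big(|\gamma_1-\gamma_2|\,n^{1/6}\big)^{-1/2}.$$

Let $\mathbf E$ average over the environment, a uniform time $t\in[0,n]$, and conditionally independent points $X_i\sim\rho_i$. Write $\approx$ for equality up to $O(n^{-1/6})$.

Suppose that $f(t,x)$ is a field built from polymer 1. Then
$$\mathbb E[(F_2-\mathbb EF_2)\,D^*f]=e^{-u}\gamma_2\,n\,\mathbf Ef(t,X_2).$$
By (2.4) and Cauchy–Schwarz,
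$$\mathbb E(D^*f)^2\le Cn\quad\Longrightarrow\quad\mathbf Ef(t,X_2)\approx0.\tag{3.1}$$
The same holds with the polymers interchanged. We construct two families of such fields.

Call a kernel $k(x,y,z)$ *local* if it is a fixed continuous, compactly supported function of $(y-x,z-x)$. The radius $R$ in the definition of $V$ is taken large compared with these supports.

**Lemma 3.2 (exchange).** *Let $K(x,y,z;\phi)=k(x,y,z)\Theta$, where $k$ is local and $\Theta$ is one of*
$$\phi(y)-\phi(x),\qquad\phi(z)-\phi(x),\qquad e^{\phi(z)-\phi(x)},\qquad\rho^\phi(z).$$
*Then for $i=1,2$,*
$$\mathbf E\int K(X_1,X_2,z;\phi_i)\,dz\approx\mathbf E\int K(X_2,X_1,z;\phi_i)\,dz.$$

*Proof.* Take $i=1$ and drop the index. In the first three cases, replace $\phi$ inside $\Theta$ by a mollification. All bounds below are uniform in the mollification, which is then removed by dominated convergence. Put
$$\mathsf a(x,y)=\int[K(x,y,z)-K(y,x,z)]\,dz,\qquad f(t,x)=\int\mathsf a(x,y)\rho_t(y)\,dy.$$
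By (3.1), it suffices to show that $\mathbb E(D^*f)^2\le Cn$. We have $\int f^2dx\le C\int\rho V^C$, so Lemma 2.1 bounds the first term of (2.2). We bound the second in three steps.

*Step 1: reduction to two replicas.* Let $\partial_\eta$ denote differentiation in $\phi$ in the direction $\eta$. There is a continuous kernel $\mathsf b_t$ such that
$$\partial_\eta f(t,x)=\int\mathsf b_t(x,y)\eta(y)\rho_t(y)\,dy.$$
Let $\rho_{t,t'}$ be the two-time density of the polymer. Since $D_{t',x'}\phi_t(y)=\gamma\rho_{t,t'}(y,x')/\rho_t(y)$,
$$D_{t',x'}f(t,x)=\gamma\int\mathsf b_t(x,y)\rho_{t,t'}(y,x')\,dy.$$
Let $\mathsf Q$ be the quenched expectation over two independent paths $X,X'$ of this polymer. The double integral in (2.2) equals
$$\gamma^2\,\mathsf Q\Big[\int_0^n\mathsf b_t(X_t,X'_t)\,dt\int_0^n\mathsf b_t(X'_t,X_t)\,dt\Big].$$
This is at most $\gamma^2\mathsf Q[U^2]$, where $U=\int_0^n\mathsf b_t(X_t,X'_t)\,dt$.

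*Step 2: a bound at fixed time.* Put $\pi_t=\rho_t\otimes\rho_t$. We claim that for $\psi\in C^1(\mathbb T^2)$,
$$\Big|\int\mathsf b_t\psi\,d\pi_t\Big|\le N_t\|\nabla\psi\|_{L^2(\pi_t)},\qquad N_t^2=C\int\rho_tV^C.\tag{3.2}$$
Let $\bar\psi(x)=\int\psi(x,y)\rho(y)\,dy$. Since $\mathsf a$ is antisymmetric, the integral in (3.2) equals
$$\frac12\iint\rho(x)\rho(y)\Big\{\partial_{\psi(x,\cdot)-\psi(y,\cdot)}\mathsf a(x,y)+\mathsf a(x,y)\big[\psi(x,y)-\psi(y,x)-\bar\psi(x)+\bar\psi(y)\big]\Big\}dx\,dy.$$

Restrict $x$ to an interval $I$ of length about $1$, and let $I^*$ be a fixed enlargement of $I$. The integrand involves only $\psi$ on $I^*\times I^*$ and $\bar\psi$ on $I^*$. It is unchanged if separate constants are subtracted from these two functions. The values of $\psi$ are integrated either over the square or along segments parallel to its diagonal.

By the Poincaré and trace inequalities, the contribution of $I$ is therefore at most
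$$CV_I^C\rho(I)^2\big(\|\nabla\psi\|_{L^2(I^*\times I^*)}+\|\bar\psi'\|_{L^2(I^*)}\big),\qquad V_I=\inf_IV.$$
On $I^*$ we have $\rho\ge c\rho(I)/V_I$. So this is at most $CV_I^C\rho(I)\|\nabla\psi\|_{L^2(I^*\times\mathbb T,\pi_t)}$. Summing over $I$ with Cauchy–Schwarz proves (3.2).

*Step 3: a quenched inequality of Kipnis–Varadhan type* (compare [KV]). We show that
$$\mathsf Q[U^2]\le4\int_0^nN_t^2\,dt.\tag{3.3}$$
Suppose first that the potential is smooth. Then $Y=(X,X')$ is a diffusion with identity diffusion matrix. Put $v_t(y)=\mathsf Q[\int_t^n\mathsf b_{t'}(Y_{t'})\,dt'\mid Y_t=y]$.

The Doob martingale of $U$ has quadratic variation $\int|\nabla v_t(Y_t)|^2dt$. Hence $\int\|\nabla v_t\|^2_{L^2(\pi_t)}dt\le\mathsf Q[U^2]$. By (3.2),
$$\mathsf Q[U^2]=2\int_0^n\!\!\int\mathsf b_tv_t\,d\pi_t\,dt\le2\Big(\int N_t^2\,dt\Big)^{1/2}\mathsf Q[U^2]^{1/2},$$
which is (3.3).

For white noise, use (C). The one-time densities $\pi^\epsilon_t$ of the smooth approximations converge uniformly to $\pi_t$, and their two-time marginals converge weakly, in probability. The function $\mathsf b_t\pi_t/\pi_t^\epsilon$ satisfies (3.2) for $\pi^\epsilon_t$, with constant $N_t\sup(\pi_t/\pi^\epsilon_t)^{1/2}$. Apply the smooth case to it and let $\epsilon\to0$.

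Finally, $\mathbb EN_t^2\le C$ by Lemma 2.1. ∎

**Lemma 3.3.** *Let $\chi(x,y,z)$ be smooth, local, and antisymmetric in $(y,z)$. Then*
$$\mathbf E\int\partial_z^2\chi(X_1,X_2,z)\,\phi_1(z)\,dz\approx-2\gamma_1^2\,\mathbf E\chi(X_1,X_2,X_1).$$
*The same holds with the polymers interchanged.*

*Proof.* Drop the index $1$. For functionals of the increments of the bridge $h=h_t$, the adjoint of $\partial_\eta$ is
$$\partial_\eta^*G=-\gamma^{-2}G\int\eta''h-\partial_\eta G.$$
Define $f^h(t,y)=\int\partial^*_{\chi(x,y,\cdot)}\rho_t(x)\,dx$. Explicitly,
$$f^h(t,y)=-\int\rho_t(x)\Big[\gamma^{-2}\!\int\partial_z^2\chi(x,y,z)h_t(z)\,dz+\chi(x,y,x)-\int\chi(x,y,z)\rho_t(z)\,dz\Big]dx.$$
Lemma 2.1 gives $\mathbb E\|f^h\|^2\le Cn$.

We claim that the second term of (2.2) vanishes. Fix $t'<t$ and $w\in\mathbb T$, and condition on $g_n$ and on the noise after time $t'$. Then $G=f^h(t,w)$ is a smooth functional of the increments of $h_{t'}$. Writing $G'$ for its functional derivative, we have $D_{t',y}G=\gamma G'(y)$.

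The derivative $D_{t,w}$ does not act on $h_{t'}$, so it commutes with $\partial^*$ at time $t'$. Hence
$$\mathbb E\int G'(y)\,D_{t,w}f^h(t',y)\,dy=\mathbb E\int D_{t,w}\rho_{t'}(x)\Big(\int\partial_{\chi(x,y,\cdot)}G'(y)\,dy\Big)dx.$$
The inner integral pairs the symmetric Hessian of $G$ with the antisymmetric kernel $\chi(x,\cdot,\cdot)$. It is therefore zero, which proves the claim.

Thus (3.1) applies to $f^h$. By time reversal it also applies to $f^g$, defined with $g_t$ in place of $h_t$. Adding the two conclusions gives the lemma, up to a multiple of $\mathbf E\int\chi(x,X_2,X_1)\rho_1(x)\,dx$. This term is $\approx0$ by Lemma 3.2 and antisymmetry. ∎

*Proof of Proposition 3.1.* Choose $\zeta,\alpha\in C_c^\infty(\mathbb R)$, with $\zeta\ge0$ even and not identically zero, $\zeta(0)=0$, and $\alpha(0)=1$. Put
$$\chi(x,y,z)=\zeta(y-x)\alpha(z-x)-\zeta(z-x)\alpha(y-x),$$
$$k(x,y,z)=\tfrac12\partial_z^2[\chi(x,y,z)+\chi(y,x,z)].$$
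Note that $\int k\,dz=0$. Lemmas 3.2 and 3.3 give
$$S_i:=\mathbf E\int k(X_1,X_2,z)\phi_i(z)\,dz\approx-2\gamma_i^2\,\mathbf E\zeta(X_1-X_2).\tag{3.4}$$

We next show that $S_1\approx S_2$. Put $w=\phi_2-\phi_1$. Let $\tilde k$ be the positive or the negative part of $k$; it is nonnegative and symmetric in $(x,y)$. Renaming the integration variables and using Lemma 3.2,
$$\begin{aligned}\mathbf E\int\tilde k(X_1,X_2,z)e^{w(z)-w(X_2)}dz&=\mathbf E\int\tilde k(x,X_1,X_2)e^{\phi_1(x)-\phi_1(X_2)}dx\\&\approx\mathbf E\int\tilde k(x,X_2,X_1)e^{\phi_1(x)-\phi_1(X_1)}dx\\&=\mathbf E\int\tilde k(X_1,X_2,z)\,dz.\end{aligned}$$
Since $v\le e^v-1$, this and its counterpart with the polymers interchanged give
$$\mathbf E\int\tilde k\,[w(z)-w(X_2)]\,dz\le Cn^{-1/6},\qquad\mathbf E\int\tilde k\,[w(X_1)-w(z)]\,dz\le Cn^{-1/6}.$$
The sum of the two left sides is $\approx0$ by Lemma 3.2, so each is $\approx0$. Subtracting the results for the two parts of $k$ gives $S_1\approx S_2$. By (3.4),
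$$|\gamma_1-\gamma_2|\,\mathbf E\zeta(X_1-X_2)\le Cn^{-1/6}.$$

Finally, $\rho_2\le CV_2\,(\zeta*\rho_2)$. So Cauchy–Schwarz gives
$$\Big(\mathbf E\int\rho_1\rho_2\Big)^2\le C\,\mathbf E\zeta(X_1-X_2)\;\mathbf E\int\rho_1\rho_2V_2.$$
The last factor is at most $\mathbf E\int(\rho_1V_1+\rho_2V_2^3)\le C$. ∎

## 4. Decorrelation under a perturbation of the noise

In this section $\gamma=1$.

**Proposition 4.1.** *We have*
$$\lim_{M\to\infty}\limsup_{n\to\infty}\,n^{-2/3}\operatorname{Cov}\big(\bar F(\xi),\bar F(\xi^{Mn^{-1/3}})\big)=0.$$

We first show that nearby polymers with a common future tend to merge. Since their total overlap is small, they are rarely near each other. We then show that with independent futures this is polynomially rarer still, and that this last probability controls the covariance.

### 4.1. Setup

Let $a_t,b_t$ be the forward solutions driven by $\xi,\xi^s$ from independent bridges. Let $g_t$ be the backward solution driven by $\xi$. For $0<s\le1$,
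$$\int_0^n\mathbb E\int_{\mathbb T}\rho^{a_t+g_t}\rho^{b_t+g_t}\,dx\,dt\le CL/s.\tag{4.1}$$

To see this, fix $g_n$ and let $G=\sum_kG_k$ be the chaos expansion of $F$ averaged over $h_0$. The integrand is the expected product of two copies of $D_{t,x}G$, the second with the noise perturbed before time $t$ only. If $t$ is the $j$th earliest of the $k$ time variables in a kernel, the perturbation contributes a factor $e^{-s(j-1)}$. So the integral is $\sum_{k\ge1}\mathbb EG_k^2\sum_{j=1}^ke^{-s(j-1)}$, and (2.4) gives (4.1).

We measure the separation of two polymers by
$$\mathcal A(a,b,g)=-\log\int\sqrt{\rho^{a+g}\rho^{b+g}}.$$
This is $1$-Lipschitz in $b$ for the supremum norm.

Fix an absolute constant $\eta\in(0,1/200]$, to be chosen at the end. For a scale $\sigma\ge\log L$, put
$$\delta=\sigma/\sqrt L,\qquad\Lambda=\delta^{-\eta},\qquad\tau=\Lambda^2\sigma.$$
We always assume that $\delta$ is small. We write $O(\delta^\infty)$ for a quantity that is $O(\delta^p)$ for every $p$, uniformly in $n,\sigma,s,t$. Events with such probability are *negligible*. Sums over $x$ run over $\lceil\delta^{-2}\rceil$ equally spaced *grid points* of $\mathbb T$.

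Call a bridge $a$ *regular* if $|a(x)-a(y)|\le\Lambda(\sigma+|x-y|^{1/2})$ for all $x,y$. Irregularity is negligible. Define
$$\mathcal E_x(a)=\{g:\ \max(a+g)\le(a+g)(x)+\tau\}.$$

We record a consequence of Lemma 2.2 for a duration $r=\varsigma^3$ with $\sigma\le\varsigma\le\Lambda^{26}\sigma$. Outside a negligible event, for all regular $g$,
$$e^{-\Lambda\varsigma}\le\mathbf W_\nu(X_r\in J)\le\mathbf W_\nu[1]\le e^{\Lambda\varsigma},\qquad\mathbf W_\nu\big[e^{g(X_r)-g(X_0)};\mathrm{Far}(\Lambda/4)\big]\le e^{-c\Lambda^2\varsigma}.\tag{4.2}$$
All of these follow from Markov's inequality. For the last one, paths in $\mathrm{Far}(k)\setminus\mathrm{Far}(k+1)$ have weight at most $e^{-ck^2\varsigma}$, and gain at most $\Lambda\varsigma(1+\sqrt{k+1})$ from $g$.

### 4.2. Merging

**Lemma 4.2.** *Let $r=\Lambda^{78}\sigma^3$. Let $a,b$ be arbitrarily coupled bridges, independent of the noise on $[0,r]$. Evolve both forward in this noise to get $a_r,b'_r$. Evolve an independent bridge $g_r$ backward to get $g$ at time $0$. Put*
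$$\mathcal E_x=\{g\in\mathcal E_x(a)\cap\mathcal E_x(b)\},\qquad\mathcal G=\{\mathcal A(a_r,b'_r,g_r)\le4\}.$$
*Then*
$$\sum_x\mathbb P(\mathcal E_x)\le C\Lambda^8\,\mathbb P(\mathcal G)+O(\delta^\infty),\tag{4.3}$$
$$\mathbb P(\mathcal A(a,b,g)\le\sigma)\le(1+\Lambda^{-1})\,\mathbb P(\mathcal G)+O(\delta^\infty).\tag{4.4}$$

*Proof.* Let $K\in\{\Lambda^4,\Lambda^{13}\}$, $\ell=K^2\sigma^2$ and $I=[x-\ell,x+\ell]$. Let $\mathcal G_x$ be the event that $\mathcal G$ holds and that both $\rho^{a+g}$ and $\rho^{b+g}$ give $I$ mass greater than $1/2$. We will prove
$$\mathbb P(\mathcal E_x\setminus\mathcal G_x)\le C\Lambda^3K^{-1}\,\mathbb P(\mathcal E_x)+O(\delta^\infty).\tag{4.5}$$

*Step 1: localization.* Put $v(y)=2\tau\min(1,\operatorname{dist}(x,y)/\ell)$, so that $\|v'\|_2\le C\Lambda^2/K$. Let $\mathcal E'_x\subset\mathcal E_x$ be the event obtained by replacing $g$ with $g+v$.

Outside a negligible event, $|\int v'dg|\le\Lambda\|v'\|_2$. The Cameron–Martin formula therefore gives
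$$\mathbb P(\mathcal E'_x)\ge(1-C\Lambda^3/K)\,\mathbb P(\mathcal E_x)-O(\delta^\infty).$$
On $\mathcal E_x'$, both $a+g$ and $b+g$ lie at least $\tau$ below their values at $x$ everywhere outside $I$. For regular bridges, each mass outside $I$ is then at most $Le^{4\Lambda\sigma-\tau}<1/2$.

*Step 2: comparison with a tilted solution*, in the spirit of [CP]. Put $\mu=\Lambda r^{-1/3}$. Run a second backward solution $g^+$ of slope $\mu$, jointly stationary with $g$ as in (B). Let
$$\kappa(z,y)=Z(0,z;r,y)\,e^{g_r(y)-g(z)},$$
and define $\kappa^+$ likewise. After projection to $\mathbb T$, the kernel $\kappa$ carries $\rho^{a+g}$ to $\rho^{a_r+g_r}$, and $\rho^{b+g}$ to $\rho^{b'_r+g_r}$.

By shear, $\kappa^+(z,\cdot)$ has the law of $\kappa(z,\cdot)$ shifted by $\mu r=\Lambda r^{2/3}$. Put $y_0=x+\mu r/2$. By (4.2), outside a negligible event,
$$\kappa\big(x+\ell,(-\infty,y_0]\big)\ge\tfrac12,\qquad\kappa^+\big(x-\ell,(y_0,\infty)\big)\ge\tfrac12.$$
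Total positivity extends the second bound to every starting point $z\in I$.

For $y\le y_0<y'$, total positivity also gives $Z(z,y)Z(x+\ell,y')\ge Z(z,y')Z(x+\ell,y)$. Integrating against $e^{g_r^+(y')}dy'$, and using that $g^+-g$ is increasing, we get
$$\kappa(z,y)\ge\tfrac12e^{-\Delta}\kappa(x+\ell,y)\qquad(z\in I,\ y\le y_0),$$
where $\Delta=(g^+-g)(x+\ell)-(g^+-g)(x-\ell)$.

Suppose that $\Delta\le1$ and that both masses of $I$ exceed $1/2$. Then the two densities at time $r$ share a component of mass at least $1/(8e)$. Hence $\mathcal G_x$ holds.

*Step 3: the event $\Delta>1$.* Use the representation (B) at time $0$, and put $S(y)=B(y)+\mu y-g(y)$. If $\Delta>1$, then $\int_{-\infty}^{x+\ell}e^S\le2\int_Ie^S$. For regular $B$ and $g$, this implies the event
$$\mathcal B_x=\big\{S(y)-S(x)\le\Lambda^2\sqrt\ell\ \text{ for all }y\in[x-\mu^{-2},x]\big\}.$$
Since $\mu^{-2}\le L/2$, the reflection principle for Brownian motion with drift gives
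$$\mathbb P(\mathcal B_x)\le C\Lambda^2\sqrt\ell\,\mu=CK\Lambda^{-23}\le C\Lambda^3/K.$$

Condition on $a,b,B$. As functions of the process $g(\cdot)-g(x)$, the event $\mathcal B_x$ is increasing and $\mathcal E_x$ is decreasing. This Gaussian process has nonnegative covariances. Pitt's correlation inequality therefore gives $\mathbb P(\mathcal E_x\cap\mathcal B_x)\le\mathbb P(\mathcal E_x)\mathbb P(\mathcal B_x)$. This proves (4.5).

*Step 4: summation.* At most $CK^2$ of the events $\mathcal G_x$ can hold together. Summing (4.5) with $K=\Lambda^4$ gives (4.3).

For regular bridges, $\Psi(a+g)\ge\max(a+g)-4\Lambda\sigma$, and likewise for $b$. If $\mathcal A(a,b,g)\le\sigma$, then, since $\log L\le\sigma$, there is a point where both functions are within $C\Lambda\sigma$ of their maxima. So $\mathcal E_x$ holds at a nearest grid point. Summing (4.5) with $K=\Lambda^{13}$, and using (4.3), gives (4.4). ∎

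Put $p_t=\sum_x\mathbb P(g\in\mathcal E_x(a_t)\cap\mathcal E_x(b_t))$, where $g$ is an independent bridge. The next lemma iterates Lemma 4.2 through smaller scales. As in [Bh], a fixed perturbation becomes weaker relative to each smaller scale, so the errors are summable.

**Lemma 4.3.** *Fix a small $\delta$, and let $s=\Lambda^{-82}/\sigma$. Then $\frac1n\int_0^np_t\,dt\le\Lambda^{92}\delta$ for large $n$.*

*Proof.* Let $\sigma_j=2^{-j}\sigma$ for $0\le j\le m$, where $\sigma_m\in[\log L,2\log L)$. Define $\delta_j,\Lambda_j,r_j$ accordingly. Put $t_0=t$ and $t_{j+1}=t_j+r_j$. The total duration is $T=\sum r_j\le\delta n$.

Apply Lemma 4.2 at scale $\sigma_j$ to $(a_{t_j},b_{t_j})$, with the noise $\xi$ on $[t_j,t_{j+1}]$. Call the resulting event $\mathcal G_j$. Let $b'$ be the evolution of $b_{t_j}$ in this noise.

Since $82\eta<1$, we have $\sqrt{sr_j}\le\sigma_j\Lambda_j^{-2}$. Apply Lemma 2.3 on a mesh of spacing $\sigma_j^2\Lambda_j^{-4}$, and use that $b'$ and $b_{t_{j+1}}$ are bridges. With probability $1-O(\delta_j^\infty)$,
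$$\|b_{t_{j+1}}-b'\|_\infty\le\sigma_j/\Lambda_j.$$
Put $q_t(z)=\mathbb P(\mathcal A(a_t,b_t,g)\le z)$. Then
$$\mathbb P(\mathcal G_j)\le q_{t_{j+1}}(4+\sigma_j/\Lambda_j)+O(\delta_j^\infty).$$
For large $n$, the argument of $q$ is at most $\sigma_{j+1}$ when $j<m$, and at most $5$ when $j=m$. Also $\prod_j(1+\Lambda_j^{-1})\le C$. So (4.3) and repeated use of (4.4) give
$$p_t\le C\Lambda^8q_{t+T}(5)+O(\delta^\infty).$$

By Hölder's inequality,
$$\Big(\int\sqrt{\rho\rho'}\Big)^3\le\int\rho\rho'\int\sqrt\rho\int\sqrt{\rho'}.$$
Together with Lemma 2.1, this gives $q_t(5)\le\Lambda\,\mathbb E\int\rho^{a_t+g}\rho^{b_t+g}+O(\delta^\infty)$.

Now integrate over $t\le n-T$ and use (4.1), noting that $L/(sn)\le C\Lambda^{82}\delta$. For $t>n-T$, use the bound $p_t\le C\Lambda^8$ from (4.3). ∎

### 4.3. Independent futures

Let $g,g'$ be independent bridges, independent of $(a_t,b_t)$. Put
$$p'_t=\sum_x\mathbb P\big(g\in\mathcal E_x(a_t),\ g'\in\mathcal E_x(b_t)\big).$$

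**Lemma 4.4.** *There is an absolute constant $c_0>0$ such that $p'_t\le C\delta^{c_0}(p_t+\Lambda^6\delta)$.*

*Proof.* Fix $x$ and write $a=a_t$. Put $U(y)=(a+g)(x)-(a+g)(x+y)$, and define $U'$ in the same way using $g'$. Let
$$\mathcal K=\{g,g'\in\mathcal E_x(a)\}=\{U\ge-\tau,\ U'\ge-\tau\}.$$
The bridges $U,U'$ have correlation $1/2$. After a linear change of variables, $\mathcal K$ confines a planar Brownian bridge to a wedge of angle $2\pi/3$. This wedge also appears in [DGK].

Planar Brownian motion started within $C\tau$ of the apex stays in the wedge for time $L/3$ with probability at most $C(\tau/\sqrt L)^{3/2}$ [Sp]. The first and last thirds of the bridge have bounded density with respect to two independent Brownian motions. Hence
$$\mathbb P(\mathcal K)\le C\Lambda^6\delta^3.\tag{4.6}$$

Let $m=\lfloor\log_2(1/\delta)\rfloor$ and $y_j=2^{-j}L$. Put
$$Y(g)=\sum_{j=1}^m\frac{g(x)-g(x+y_j)}{\sqrt{y_j}}.$$
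This is a centered Gaussian variable with variance at most $Cm$.

All covariances of $(U,U')$ are nonnegative. So $\mathbb P(\mathcal K\mid U(y_j)=z)$ is nondecreasing in $z$, and it vanishes for $z<-\tau$. Since $\tau\le\sqrt{y_j}$,
$$\mathbb E[U(y_j)\mid\mathcal K]\ge\mathbb E[U(y_j)\mid U(y_j)\ge-\tau]\ge c\sqrt{y_j}.$$
Gaussian regression gives $\mathbb E[g(x)-g(x+y)\mid U,U']=(2U(y)-U'(y))/3$. By symmetry between $U$ and $U'$, it follows that $\mathbb E[Y\mid\mathcal K]\ge2c_1m$ for an absolute $c_1>0$.

The set $\mathcal K$ is convex. By the Brascamp–Lieb inequality, $Y$ has variance at most $Cm$ under $\mathbb P(\cdot\mid\mathcal K)$ and under each of its exponential tilts by $Y$. So $Y$ is sub-Gaussian under $\mathbb P(\cdot\mid\mathcal K)$. For $\mathcal T=\{Y(g)\ge c_1m\}$, we conclude that
$$\mathbb P(\mathcal T)\le C\delta^{c_0},\qquad\mathbb P(\mathcal T^c\mid\mathcal K)\le C\delta^{c_0}.\tag{4.7}$$

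Realize $\xi$ and $\xi^s$ as conditionally independent $s/2$-perturbations of a common noise $\xi_*$. Then $a_t,b_t$ are conditionally i.i.d. given $\xi_*$. For deterministic $g$, put $w(g)=\mathbb P(g\in\mathcal E_x(a_t)\mid\xi_*)$.

The terms of $p_t$ and $p'_t$ at $x$ are $\mathbb E[w(g)^2]$ and $\mathbb E[(\mathbb E_gw)^2]$ respectively. Split $\mathbb E_gw$ according to $\mathcal T$. Using Cauchy–Schwarz on $\mathcal T$ and Jensen's inequality on $\mathcal T^c$,
$$\mathbb E[(\mathbb E_gw)^2]\le2\,\mathbb P(\mathcal T)\,\mathbb E[w(g)^2]+2\,\mathbb P(\mathcal K\cap\mathcal T^c).$$
Insert (4.6) and (4.7), and sum over $x$. ∎

### 4.4. Proof of Proposition 4.1

Fix a small $\delta$, let $s$ be as in Lemma 4.3, and now put $r=\sigma^3$. Up to deterministic terms, $\mathbb E_g\Psi(a_t+g)$ and $\mathbb E_g\Psi(b_t+g)$ are martingales in their joint filtration. They are independent at time $0$. At time $n$ their covariance is $\operatorname{Cov}(\bar F(\xi),\bar F(\xi^s))$.

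The covariance of their increments over $[t,t+r]$ is
$$C_t=\mathbb E\operatorname{Cov}\big(F_r^{a_t,g}(\xi),\,F_r^{b_t,g'}(\xi^s)\,\big|\,a_t,b_t,g,g'\big),$$
where both free energies use the noise on $[t,t+r]$. We claim that
$$C_t\le\tau^2p'_t+C\tau+L\cdot O(\delta^\infty).\tag{4.8}$$

Put $\hat F=F_r^{a_t,g}+r/24-\max(a_t+g)$. Let $\mathcal M$ be the set where $a_t+g$ is within $\tau/2$ of its maximum. Define $\tilde F$ in the same way as $\hat F$, but keep only paths that start in $\mathcal M$ and are not in $\mathrm{Far}(\Lambda/4)$, and truncate the result to $[-\tau,\tau]$.

Suppose that the bridges are regular and that (4.2) holds on a cover of $\mathbb T$ by intervals of length $\sigma^2$. The interval containing the maximum gives $\hat F\ge-C\Lambda\sigma$. A path outside $\mathrm{Far}(\Lambda/4)$ gains at most $C\Lambda^{3/2}\sigma$ from $g(X_r)-g(X_0)$. Hence $\hat F\le C\Lambda^{3/2}\sigma$, and the discarded paths contribute at most $e^{-c\Lambda^2\sigma}$ to $e^{\hat F}$.

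So $|\hat F-\tilde F|\le1$ outside a negligible event. With (2.3), this gives
$$\|\hat F-\tilde F\|_2\le1+\sqrt L\cdot O(\delta^\infty).$$

Define $\mathcal M'$ and $\tilde F'$ likewise from $(b_t,g',\xi^s)$. If $\operatorname{dist}(\mathcal M,\mathcal M')>\Lambda\sigma^2$, then $\tilde F$ and $\tilde F'$ are conditionally independent by locality. Otherwise, for regular bridges, $g\in\mathcal E_x(a_t)$ and $g'\in\mathcal E_x(b_t)$ for some grid point $x$. This proves (4.8).

Partition $[0,n]$ into blocks of length $r$, and average over the offset of the partition. By stationarity, the variance of a martingale increment is proportional to its duration. So the two incomplete blocks contribute at most $CLr/n\le C\delta^3L$.

We have $n/r\le C\delta^{-3}$ and $\tau^2=\Lambda^4\delta^2L$. Therefore (4.8) and Lemmas 4.3 and 4.4 give
$$\limsup_{n\to\infty}L^{-1}\operatorname{Cov}(\bar F(\xi),\bar F(\xi^s))\le C\Lambda^{96}\delta^{c_0}+C\delta^3.$$
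Choose $\eta=\min(c_0,1)/200$. The right side then tends to $0$ with $\delta$. For fixed $\delta$, the parameter $s$ is a constant multiple of $n^{-1/3}$. Since the covariance is nonnegative and nonincreasing in $s$, the proposition follows. ∎

## 5. Proofs of the theorems

Rescale as in Section 1, with $n=\beta^4$ in Theorem 2. The stable half of Theorem 2 follows at once from Lemma 2.3, shear, and Wu's theorem.

For the two independence statements we may pass to subsequences. If $\beta_2/\beta_1\to\infty$, Theorem 1 is [GGH, Theorem 1.7]. It remains to compare polymer 1, with inverse temperature $1$ and noise $\xi$, with polymer 2 in one of two cases:

* **Case T.** It has noise $\xi$ and inverse temperature $\gamma_n$, where $\gamma_n$ converges and $(\gamma_n-1)n^{1/6}\to\infty$.
* **Case D.** It has inverse temperature $1$ and noise $\xi^{s_n}$, where $s_nn^{1/3}\to\infty$.

**Step 1: the covariance on the cylinder.** We claim that
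$$\operatorname{Cov}(\bar F_1,\bar F_2)=o(n^{2/3}).\tag{5.1}$$
In Case D this is Proposition 4.1. In Case T, split (2.1) at $s=Mn^{-1/3}$. Proposition 3.1 and Cauchy–Schwarz give
$$0\le\operatorname{Cov}(\bar F_1,\bar F_2)\le\frac{CMn^{2/3}}{((\gamma_n-1)n^{1/6})^{1/2}}+\Big(\operatorname{Cov}\big(\bar F_1(\xi),\bar F_1(\xi^{2s})\big)\operatorname{Var}\bar F_2\Big)^{1/2}.$$
Let $n\to\infty$ and then $M\to\infty$, using (2.4) and Proposition 4.1.

**Step 2: deterministic boundary data.** For any fixed boundary data, the covariance of the two free energies is nonnegative, by (2.1) and (2.4). Its average over four independent bridges is the left side of (5.1).

Consider boundary functions of the form $n^{1/3}\varphi(n^{-2/3}\,\cdot)$, with each $\varphi$ fixed, continuous and $A$-periodic. For each $\epsilon>0$, the four bridges lie within $\epsilon n^{1/3}$ of four such functions, modulo constants, with probability bounded below uniformly in $n$. On this event, the Lipschitz property and (2.3) show that the two covariances differ by $O(\epsilon n^{2/3})$. Hence the covariance is $o(n^{2/3})$ for all boundary data of this form.

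Next take finitely many such boundary data for each polymer. Let $\mathbf F_i=(F_{i,j})_j$ be the vectors of free energies, centered and divided by $n^{1/3}$. All their Malliavin derivatives are nonnegative. So for smooth bounded Lipschitz functions $\Phi_1,\Phi_2$, formula (2.1) gives the following form of Newman's inequality [Ne]:
$$|\operatorname{Cov}(\Phi_1(\mathbf F_1),\Phi_2(\mathbf F_2))|\le C\sum_{j,k}\operatorname{Cov}(F_{1,j},F_{2,k})\longrightarrow0.\tag{5.2}$$

**Step 3: from the cylinder to the line.** Build the periodic noise from the restriction of the line noise to $[-L/2,L/2)$. Fix $x,y\in\mathbb R$ and $N\ge1$. On $[-A/2,A/2]$, take the two boundary functions
$$\varphi=-N\min(|\cdot-x|,1),\qquad\psi=-N\min(|\cdot-y|,1).$$
Let $F$ be the corresponding free energy of either polymer. We claim that
$$n^{-1/3}\big(F-\log Z^{\mathrm{line}}(0,xn^{2/3};n,yn^{2/3})\big)\to0\tag{5.3}$$
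in probability, as $n\to\infty$, then $N\to\infty$, then $A\to\infty$.

By (2.3), paths starting outside $[x-1,x+1]n^{2/3}$ may be discarded as $N\to\infty$. Among the other paths, those in $\mathrm{Far}(A/4)$ may be discarded as $A\to\infty$, uniformly in $N$. This holds for both noises, by Lemma 2.2. The remaining paths have the same weight for the two noises.

We may therefore replace $e^F$ by the integral of $e^{n^{1/3}(\varphi+\psi)}Z^{\mathrm{line}}$ over the rescaled rectangle $[x-1,x+1]\times[-A/2,A/2]$. By Wu's theorem, the rescaled logarithm of $Z^{\mathrm{line}}$ is tight as a continuous function on this rectangle. Laplace's method, followed by $N\to\infty$, proves (5.3).

By (5.2) and (5.3), the two rescaled fields $\log Z^{\mathrm{line}}(0,\cdot\,;n,\cdot)$ are asymptotically independent. Replacing $n$ by $(t'-t)n$ gives the same conclusion for every strip $[tn,t'n]$.

**Step 4: several times.** By Wu's theorem, the pairs in Theorems 1 and 2 are tight, and both marginals of any limit are directed landscapes.

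Fix $t_0<\dots<t_m$. The pairs of fields across different strips $[t_j,t_{j+1}]$ are independent, because they use disjoint parts of the noise. Within each pair, the two limiting fields are independent by Step 3. By the metric composition law, these fields determine the values of each landscape between any two of the times $t_j$. Hence the two landscapes are independent. This proves Theorems 1 and 2. ∎

## References

[AHT] D. Ahlberg, M. Hillairet, E. Toropova, *Noise sensitivity in last-passage percolation*, arXiv:2601.05361.

[AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *The Green's function of the parabolic Anderson model and the continuum directed polymer*, arXiv:2208.11255.

[Bh] M. Bhatia, *A non-trivial dynamics on the directed landscape*, arXiv:2609.35124.

[CG1] I. Corwin, P. Ghosal, *Lower tail of the KPZ equation*, Duke Math. J. 169 (2020).

[CG2] I. Corwin, P. Ghosal, *KPZ equation tails for general initial data*, Electron. J. Probab. 25 (2020).

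[CGS] I. Corwin, Y. Gu, E. Sorensen, *Periodic Pitman transforms and jointly invariant measures*, arXiv:2409.03613.

[Ch] S. Chatterjee, *Superconcentration and Related Topics*, Springer, 2014.

[CP] E. Cator, L. Pimentel, *On the local fluctuations of last-passage percolation models*, Stochastic Process. Appl. 125 (2015).

[DGK] A. Dunlap, Y. Gu, T. Komorowski, *Fluctuation exponents of the KPZ equation on a large torus*, Comm. Pure Appl. Math. 76 (2023).

[DOV] D. Dauvergne, J. Ortmann, B. Virág, *The directed landscape*, Acta Math. 229 (2022).

[FH] D. Fisher, D. Huse, *Directed paths in a random potential*, Phys. Rev. B 43 (1991).

[GGH] S. Ganguly, V. Ginsburg, Z. Himwich, *Temperature chaos in directed polymers*, arXiv:2607.18194.

[GH] S. Ganguly, A. Hammond, *Stability and chaos in dynamical last passage percolation*, Comm. Amer. Math. Soc. 4 (2024).

[HaP] M. Hairer, É. Pardoux, *A Wong–Zakai theorem for stochastic PDEs*, J. Math. Soc. Japan 67 (2015).

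[HiP] Z. Himwich, S. Parekh, *The directed landscape is a black noise*, arXiv:2404.16801.

[KV] C. Kipnis, S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).

[Ne] C. Newman, *Normal fluctuations and the FKG inequalities*, Comm. Math. Phys. 74 (1980).

[Nu] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.

[PV] G. Paouris, P. Valettas, *A Gaussian small deviation inequality for convex functions*, Ann. Probab. 46 (2018).

[Sp] F. Spitzer, *Some theorems concerning 2-dimensional Brownian motion*, Trans. Amer. Math. Soc. 87 (1958).

[Wu] X. Wu, *The KPZ equation and the directed landscape*, arXiv:2301.00547.
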